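# A short proof of strong convergence to $q$-Gaussians, for all $-1<q<1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caspers and Chen proved that an Erdős–Rényi tensor-GUE model converges strongly to a $q$-Gaussian family for $|q|<\sqrt2-1$, uniformly over matrix coefficients larger than the model itself. We give a short proof that uses no earlier strong convergence theorem. It applies to the same model, covers all $-1<q<1$, and gives explicit dimensions. It rests on an elementary norm inequality for the $q$-commutation relations. This inequality also shows that the Fock representation of their universal $C^*$-algebra is faithful for all $-1<q<1$.

## 1. Introduction

### The theorem

Fix $r\ge1$ and $-1<q<1$. Write $[n]=\{1,\dots,n\}$, let $\operatorname{tr}$ be the normalized trace, and put $0^0=1$. Inner products are linear in the first variable.

Let $F_n=(\mathbb C^r)^{\otimes n}$, with basis $e_v$ indexed by words $v\in[r]^n$ and with the form
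$$\langle e_v,e_u\rangle=\sum_{\sigma\in S_n}q^{\operatorname{inv}\sigma}\prod_i\delta_{u_i,v_{\sigma(i)}}.$$
Bożejko and Speicher [BS] showed that this form is positive definite. They also showed that the operators $\ell_ae_v=e_{av}$ are bounded on $F=\bigoplus_{n\ge0}F_n$ and satisfy the *$q$-relations*
$$T_a^*T_b=\delta_{ab}+qT_bT_a^*\qquad(a,b\in[r]).\tag{1}$$
The vacuum $\Omega=e_\varnothing$ satisfies $\ell_a^*\Omega=0$. The *$q$-Gaussians* are $s_a=\ell_a+\ell_a^*$, with state $\tau=\langle\,\cdot\,\Omega,\Omega\rangle$.

The model of [CC] is defined as follows. Let $V=[k]\times[r]$ and $V_a=[k]\times\{a\}$. Let $\Gamma$ be the Erdős–Rényi graph on $V$ with edge probability $|q|$. Take one tensor factor $\mathbb C^{N_k}$ for each subset of $V$ of size one or two, and put
$$K_v=\{\{u,v\}:u\in V,\ u\not\sim v\}.$$
Thus $\{v\}\in K_v$, and $K_u\cap K_v=\varnothing$ exactly when $u\sim v$.

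Given $\Gamma$, let $G_v$ be independent normalized GUE matrices, with $G_v$ acting on the factors in $K_v$ and as the identity on the others. If $q<0$, let $c_v\in M_{\nu_k}$ be anticommuting self-adjoint unitaries; one can take $\nu_k=2^{rk}$. If $q\ge0$, let $c_v=1$ and $\nu_k=1$. Set
$$X^{(k)}_a=\frac1{\sqrt k}\sum_{v\in V_a}c_v\otimes G_v\in M_{n_k},\qquad n_k=\nu_kN_k^{\binom{rk+1}2}.$$
For $P=\sum_wA_w\otimes x_w\in M_D\otimes\mathbb C\langle x_1,\dots,x_r\rangle$, write $\Lambda(P)=\sum_w\|A_w\|$.

**Theorem 1.** *Let $-1<q<1$, and suppose that $N_k\to\infty$ and $\log(n_kD_k)=o(N_k)$. Fix $d\ge1$ and $\varepsilon>0$. Let $P$ range over polynomials of degree at most $d$ with coefficients in $M_D$, $D\le D_k$. Then:*

1. $\displaystyle\sup_{\Lambda(P)\le1}\mathbb P\Big(\big|\|P(X^{(k)})\|-\|P(s)\|\big|>\varepsilon\Big)\to0$.
2. $\displaystyle\sup_{P\ne0}\mathbb P\Big(\Big|\frac{\|P(X^{(k)})\|}{\|P(s)\|}-1\Big|>\varepsilon\Big)\to0$.
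3. $\operatorname{tr}Q(X^{(k)})\to\tau(Q(s))$ *in probability for every scalar polynomial $Q$.*

For example, if $\nu_k\le2^{rk}$, one can take $N_k=2k^3$ and $D_k=n_k^2>n_k$. For any other $\nu_k$, the choice $D_k=n_k^2$ is allowed once $N_k$ is large enough.

### Previous results

For $|q|$ below a threshold depending on $r$, strong matrix models follow from free transport [GS] and the Haagerup–Thorbjørnsen theorem [HT].

The main theorem of Caspers and Chen [CC, Theorem 6.11] gives conclusions 1–3, for fixed $d$, for some non-explicit $N_k$ and some $D_k>n_k$. It assumes that the Fock representation of the universal $C^*$-algebra of (1) is faithful. This was known for $|q|<\sqrt2-1$ [JSW] and was expected in general [Ku].

Their proof first approximates $s$ by infinite-dimensional graph-product operators. That stage uses faithfulness, nuclearity via [Ku], Choi–Effros lifting and exactness. It then approximates those operators by matrices, using the quantitative strong convergence theorems of [CGvH], the universality theorem of [BvH], and linearization.

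Two later papers are relevant. Bandeira, Kunisky, Nizić-Nikolac, Pesenti and Wang [B2] proved strong convergence of directed Kikuchi matrices to a single $q$-Gaussian for $0<q<1$. Davis [Da, Theorem 13.1] constructed strongly convergent Gaussian models, along a suitable sequence of dimensions, for all $-1<q<1$ and also for mixed parameters. The existence of strong models and the MF property in the full range are therefore due to Davis. I compare only with his result as stated in his abstract and introduction, which does not assert uniformity over growing coefficients. The only earlier proof of conclusions 1–2 that I know is the one in [CC].

### What is new

The proof below works directly with the matrices and needs none of the tools just listed. Besides the construction of $F$ and basic $C^*$-algebra theory, it uses only Hermite expansions and the Gaussian Poincaré inequality. It also removes the restriction on $q$ in [CC] and replaces the diagonal choice of dimensions by an explicit condition.

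The main new ingredient is the following inequality. Let $\Pi_d$ be the projection of $F$ onto $F_0\oplus\dots\oplus F_d$.

**Theorem 2.** *There is a constant $C=C(q,r)$ with the following property. Let $T_1,\dots,T_r\in B(\mathcal K)$ satisfy (1). Let $\pi$ be a unital representation on $\mathcal K$ of a unital $C^*$-algebra $\mathcal B$, commuting with the $T_a$. For a $*$-polynomial $Q=\sum_wb_w\otimes w$ of degree at most $d$ with $b_w\in\mathcal B$, put*
$$Q(T)=\sum_w\pi(b_w)w(T),\qquad Q(\ell)=\sum_wb_w\otimes w(\ell)\in\mathcal B\otimes_{\min}B(F).$$
*Then*
$$\|Q(T)\|\le C(d+1)^2\,\|\Pi_dQ(\ell)\Pi_d\|,\tag{2}$$
$$\|Q(T)\|\le\|Q(\ell)\|.\tag{3}$$

With $\mathcal B=\mathbb C$, (3) says that the Fock representation of the universal $C^*$-algebra of (1) is faithful for every $-1<q<1$. I know of no earlier proof of this. In Theorem 1, inequality (3) gives the upper norm bound and (2) gives the lower one.

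### Borrowed ideas

The use of approximate $q$-relations, controlled by the clique number and the centred adjacency matrix and made exact in a limit algebra, comes from [CC]; see also [Sh]. Viewing a Gaussian matrix as an operator on low-degree polynomials, and the block matrix in Step 1 of Lemma 6, come from [B1]; see also [BKM].

Inequality (2) is a relative of the Haagerup-type inequalities of Bożejko [Bo] and Nou [No]. Removing a polynomial loss by taking powers is a known device, used for $q$-Gaussians by Miyagawa [Mi] following Brannan. Lemma 3 is a form of the $q$-Wick formula [EP], and (6) is due to Bożejko [Bo]. Lemma 5 is the antipode identity for the braided tensor algebra [Ma]; related inversion arguments appear in [Av, Wa]. Everything we need from these sources is proved below.

## 2. Proof of Theorem 2

We put $Q$ in normal order, bound $Q(T)$ by its coefficients (Lemma 4), and recover those coefficients from $Q(\ell)$ (Lemma 5).

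For a word $v$ of length $n$, put $T_v=T_{v_1}\cdots T_{v_n}$, and extend $e_v\mapsto T_v$ to a linear map $\xi\mapsto T(\xi)$. For $J=\{j_1<\dots<j_i\}\subseteq[n]$, let $v_J$ be the corresponding subword, let $J^c=[n]\setminus J$, and put
$$\iota(J)=\#\{(j',j)\in J^c\times J:j'<j\}=\sum_h(j_h-h).$$

**Lemma 3.** *For words $u,v$,*
$$T_u^*T_v=\sum_{|I|=|J|}q^{\iota(I)+\iota(J)+|I^c||J^c|}\,\langle e_{v_J},e_{u_I}\rangle\,T_{v_{J^c}}T_{u_{I^c}}^*,\tag{4}$$
*where $I$ and $J$ are sets of positions in $u$ and $v$ respectively.*

*Proof.* Use (1) to move $T_{u_1}^*,T_{u_2}^*,\dots$ to the right, in this order. Each either cancels against some $T_{v_j}$ with the same letter, or passes all the remaining $T_{v_j}$. The resulting terms are indexed by bijections $\sigma:I\to J$ with $u_i=v_{\sigma(i)}$, and each passing contributes a factor $q$.

Position $i$ passes position $j$ exactly when
$$(i\notin I\text{ or }j<\sigma(i))\quad\text{and}\quad(j\notin J\text{ or }i<\sigma^{-1}(j)).$$
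The numbers of such pairs in $I^c\times J^c$, $I\times J^c$, $I^c\times J$ and $I\times J$ are respectively $|I^c||J^c|$, $\iota(J)$, $\iota(I)$ and $\operatorname{inv}\sigma$. Summing over $\sigma$ gives the inner product in (4). ∎

Let $\mu(e_u\otimes e_w)=e_{uw}$ be concatenation on the algebraic direct sum of the $F_n$. Let $\mu_{i,j}:F_i\otimes F_j\to F_{i+j}$ be its components, and let $\Delta=\mu^*$, computed degree by degree. Since $\langle\Delta e_v,e_u\otimes e_w\rangle=\langle\ell_u^*\ell_v\Omega,e_w\rangle$, formula (4) for $T=\ell$ gives
$$\Delta e_v=\sum_Jq^{\iota(J)}e_{v_J}\otimes e_{v_{J^c}}.\tag{5}$$

So $\mu_{i,j}^*\mu_{i,j}$ is a combination of permutations of tensor factors, with coefficients $q^{\iota(J)}$ for $|J|=i$. Its eigenvalue $\|\mu_{i,j}\|^2$ is at most its norm for the Euclidean inner product. Therefore
$$\|\mu_{i,j}\|^2\le\sum_{|J|=i}|q|^{\iota(J)}\le\kappa:=\prod_{h\ge1}(1-|q|^h)^{-1}.\tag{6}$$
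The second inequality holds because the numbers $j_h-h$ form an integer partition of $\iota(J)$ that determines $J$.

**Lemma 4.** *Define $T^{(n)}:F_n\otimes\mathcal K\to\mathcal K$ by $T^{(n)}(\xi\otimes y)=T(\xi)y$. Then $\sup_n\|T^{(n)}\|^2\le C_0$, where $C_0$ depends only on $q$ and $r$.*

*Proof.* Put $\rho_n=\|T^{(n)}\|^2$. For $h\le n$, choose an orthonormal basis $(f_{h\alpha})_{\alpha\le r^h}$ of $F_h$ and write
$$\mu_{n-h,h}^*\xi=\sum_\alpha\Delta_{h\alpha}\xi\otimes f_{h\alpha}\qquad(\xi\in F_n).$$
Then $\|\Delta_{h\alpha}\|^2\le\kappa$ and $\|T(f_{h\alpha})\|^2\le\rho_h$.

For $|u|=|v|=n$, group the terms of (4) by $h=|I^c|=|J^c|$ and use (5). This gives
$$T_u^*T_v=\sum_{h=0}^nq^{h^2}\sum_{\alpha,\beta}\langle\Delta_{h\beta}e_v,\Delta_{h\alpha}e_u\rangle\,T(f_{h\beta})T(f_{h\alpha})^*.$$
Equivalently,
$$T^{(n)*}T^{(n)}=\sum_{h=0}^nq^{h^2}\sum_{\alpha,\beta}\Delta_{h\alpha}^*\Delta_{h\beta}\otimes T(f_{h\beta})T(f_{h\alpha})^*.$$
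Hence
$$\rho_n\le\kappa\sum_{h=0}^n|q|^{h^2}r^{2h}\rho_h.$$

Choose $h_0$ with $\kappa\sum_{h>h_0}|q|^{h^2}r^{2h}\le\frac12$. By (1), $\|T_a\|^2\le(1-|q|)^{-1}$, so the terms with $h\le h_0$ contribute at most a constant $C'(q,r)$. Thus
$$\max_{j\le n}\rho_j\le C'+\tfrac12\max_{j\le n}\rho_j,$$
and we can take $C_0=2C'$. ∎

For linear maps $A,B$ on the algebraic direct sum of the $F_n$, define
$$A\star B=\mu(A\otimes B)\Delta.$$
This product is associative, because $\mu$ is associative and $\Delta=\mu^*$. Its unit is $\Pi_0$.

Let $\bar v$ be the reversal of the word $v$, and define
$$Se_v=(-1)^{|v|}q^{\binom{|v|}2}e_{\bar v}.$$
Reversal is an isometry of $F_h$, since conjugation by $i\mapsto h+1-i$ preserves the number of inversions. So $S_h=S|_{F_h}$ has norm $|q|^{\binom h2}$.

**Lemma 5.** $\mathrm{id}\star S=\Pi_0$.

*Proof.* Both sides fix $\Omega$. For $|v|=n\ge1$, (5) gives
$$(\mathrm{id}\star S)e_v=\sum_J(-1)^{|J^c|}q^{\iota(J)+\binom{|J^c|}2}\,e_{v_J\overline{v_{J^c}}}.$$
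Pair each $J\not\ni n$ with $J\cup\{n\}$. The two words are equal and the signs are opposite. The powers of $q$ agree, because adding $n$ raises $\iota(J)$ by $|J^c|-1$ and lowers $\binom{|J^c|}2$ by the same amount. So the sum is zero. ∎

**Proof of Theorem 2.** Rewriting $Q$ by means of (1) changes neither $Q(T)$ nor $Q(\ell)$, and does not raise the degree. So we may assume that, in formal variables $t_a$,
$$Q=\sum_{|u|,|v|\le d}b_{uv}\otimes t_ut_v^*.$$
Let $\theta_{uv}=\langle\,\cdot\,,e_v\rangle e_u$, and put
$$A_{ij}=\sum_{|u|=i,\,|v|=j}b_{uv}\otimes\theta_{uv}\in\mathcal B\otimes B(F_j,F_i).$$
For $|u|=i$ and $|v|=j$ we have $\pi(b_{uv})T_uT_v^*=T^{(i)}(\theta_{uv}\otimes\pi(b_{uv}))T^{(j)*}$. Since $\pi$ is completely contractive, Lemma 4 gives
$$\|Q(T)\|\le C_0\sum_{i,j=0}^d\|A_{ij}\|.\tag{7}$$

In the Fock representation, the same factorization reads $\ell_u\ell_v^*=\theta_{uv}\star\mathrm{id}$. By Lemma 5, $\theta_{uv}=(\ell_u\ell_v^*)\star S$. Tensor with $b_{uv}$, sum over $u,v$, and take the block from $F_j$ to $F_i$. We get
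$$A_{ij}=\sum_{h=0}^{\min(i,j)}\mu_{i-h,h}\big(Q(\ell)_{i-h,j-h}\otimes S_h\big)\mu_{j-h,h}^*,$$
where $Q(\ell)_{i',j'}$ denotes the block of $Q(\ell)$ from $F_{j'}$ to $F_{i'}$. By (6), for $i,j\le d$,
$$\|A_{ij}\|\le\kappa\sum_{h\ge0}|q|^{\binom h2}\,\|\Pi_dQ(\ell)\Pi_d\|.$$
Together with (7), this proves (2).

Applying (2) to $(Q^*Q)^j$ gives $\|Q(T)\|^{2j}\le C(2jd+1)^2\|Q(\ell)\|^{2j}$. Take $2j$-th roots and let $j\to\infty$ to obtain (3). ∎

## 3. The matrices nearly satisfy the $q$-relations

In this section $k$, $N=N_k$, $n=n_k$, $D$ and the graph $\Gamma$ are fixed, and $u,v$ denote vertices.

Put $\epsilon_{uv}=0$ if $u\not\sim v$, which includes the case $u=v$. If $u\sim v$, put $\epsilon_{uv}=1$ for $q\ge0$ and $\epsilon_{uv}=-1$ for $q<0$. Let $\omega(U)$ be the largest size of a clique in $U\subseteq V$, and set
$$W=(\epsilon_{uv}-q)_{u,v\in V},\qquad\eta(\Gamma)=\frac{\omega(V)\|W\|}k.$$

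Choose Hermitian matrices $Y_1,\dots,Y_{N^2}$ such that the $\sqrt NY_\gamma$ form a Hilbert–Schmidt orthonormal basis of $M_N$. Then $\sum_\gamma Y_\gamma^2=1$. By the definition of the GUE,
$$c_v\otimes G_v=\sum_{\alpha\in[N^2]^{K_v}}g_{v\alpha}B_{v\alpha},\qquad B_{v\alpha}=c_v\otimes\bigotimes_{j\in K_v}Y_{\alpha_j}.$$
Here the $g_{v\alpha}$ are independent standard real Gaussians, and identities on the other factors are understood. We have
$$\sum_\alpha B_{v\alpha}^2=1,\qquad\operatorname{tr}(B_{v\alpha}B_{v\beta})=\delta_{\alpha\beta}N^{-2|K_v|}.\tag{8}$$

Let $\mathcal H$ be the space of $\mathbb C^D\otimes\mathbb C^n$-valued polynomials in the $g_{v\alpha}$, with inner product $\mathbb E\langle f,f'\rangle$. Let $\mathcal H_m$ be the finite-dimensional subspace of polynomials of degree at most $m$. For an operator $Z$ on $\mathcal H$, let $\|Z\|_m$ be the norm of its restriction $\mathcal H_m\to\mathcal H$.

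The partial derivatives $\partial_i$, where $i=(v,\alpha)$, satisfy
$$\partial_i^*=g_i-\partial_i,\qquad\partial_i\partial_j^*=\delta_{ij}+\partial_j^*\partial_i.$$
The operator $\sum_i\partial_i^*\partial_i$ multiplies each Hermite polynomial by its degree. So, writing $\nabla_vf=(\partial_{v\alpha}f)_\alpha$, we have
$$\sum_v\|\nabla_vf\|^2\le m\|f\|^2\qquad(f\in\mathcal H_m).\tag{9}$$

Define
$$\lambda_v=\sum_\alpha B_{v\alpha}\partial_{v\alpha}^*,\qquad L_a=\frac1{\sqrt k}\sum_{v\in V_a}\lambda_v.$$
Then $L_a+L_a^*$ is exactly multiplication by the random matrix $X_a^{(k)}$. The operator $L_a$ raises the degree by at most one, while $L_a^*$ lowers the degree and kills constants.

**Lemma 6.** *Let $E_{ab}=L_a^*L_b-\delta_{ab}-qL_bL_a^*$. For every $m\ge0$,*
$$\|E_{ab}\|_m\le\frac mN+\Big(1+\frac mN\Big)\eta(\Gamma),\qquad\|L_a^*\|_m^2\le\|L_a\|_m^2\le\frac{1+\|E_{aa}\|_m}{1-|q|}.$$

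*Proof. Step 1: a pair of vertices.* We claim that
$$\lambda_u^*\lambda_v=\delta_{uv}+\epsilon_{uv}\lambda_v\lambda_u^*+R_{uv},\qquad|\langle R_{uv}f,f'\rangle|\le\frac1N\|\nabla_uf\|\,\|\nabla_vf'\|.\tag{10}$$
By (8),
$$\lambda_u^*\lambda_v=\delta_{uv}+\sum_{\alpha,\beta}B_{u\alpha}B_{v\beta}\,\partial_{v\beta}^*\partial_{u\alpha}.$$
If $u\sim v$, then $B_{u\alpha}B_{v\beta}=\epsilon_{uv}B_{v\beta}B_{u\alpha}$, so (10) holds with $R_{uv}=0$.

Otherwise $K_u\cap K_v\ne\varnothing$, and $R_{uv}$ is the displayed sum. It suffices to show that the block matrix with entry $B_{u\alpha}B_{v\beta}$ in row $\beta$ and column $\alpha$ has norm at most $1/N$. This matrix is the tensor product of the unitary $c_uc_v$, identities, and the following factors:

- the row $[Y_\gamma]_\gamma$ for each element of $K_u\setminus K_v$;
- the column $[Y_{\gamma'}]_{\gamma'}$ for each element of $K_v\setminus K_u$;
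- the matrix $[Y_\gamma Y_{\gamma'}]_{\gamma',\gamma}$ for each element of $K_u\cap K_v$.

The rows and columns have norm $1$. In the third factor, replace the orthonormal basis $\sqrt NY_\gamma$ by the matrix units $e_{ij}$. This multiplies the factor on both sides by unitaries, and turns it into $N^{-1}[e_{ij}e_{i'j'}]_{(i',j'),(i,j)}$. The bracketed matrix sends the basis vector indexed by $((i,j),l)$ to the one indexed by $((j,l),i)$, so it is a permutation matrix. The third factor therefore has norm $1/N$, which proves (10).

*Step 2: a clique bound.* For $U\subseteq V$, let $\rho(U)$ be the least constant such that $\sum_{v\in U}\|\lambda_v^*f\|^2\le\rho(U)\|f\|^2$ for all $f\in\mathcal H_m$. We claim that
$$\rho(U)\le(1+m/N)\,\omega(U).\tag{11}$$
This is clear for $U=\varnothing$. Otherwise, let $U_v$ be the set of neighbours of $v$ in $U$. For $f_v\in\mathcal H_m$, with all sums over $U$, (10) gives
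$$\begin{aligned}\Big\|\sum_v\lambda_vf_v\Big\|^2&\le\sum_v\|f_v\|^2+\sum_{u\sim v}\|\lambda_u^*f_v\|\,\|\lambda_v^*f_u\|+\frac1N\sum_{u,v}\|\nabla_uf_v\|\,\|\nabla_vf_u\|\\&\le\sum_v\Big(\|f_v\|^2+\sum_{u\in U_v}\|\lambda_u^*f_v\|^2+\frac1N\sum_u\|\nabla_uf_v\|^2\Big)\\&\le\Big(1+\max_{v\in U}\rho(U_v)+\frac mN\Big)\sum_v\|f_v\|^2.\end{aligned}$$
The second line uses $xy\le(x^2+y^2)/2$ and symmetry in the ordered pair $(u,v)$. The third uses (9).

Now take $f_v=\lambda_v^*f$, so that $\sum_v\|f_v\|^2=\langle\sum_v\lambda_vf_v,f\rangle$. Cauchy–Schwarz gives
$$\rho(U)\le1+m/N+\max_{v\in U}\rho(U_v).$$
Since $\omega(U_v)\le\omega(U)-1$, (11) follows by induction.

*Step 3: averaging.* By (10),
$$E_{ab}=\frac1k\sum_{u\in V_a,\ v\in V_b}\big(W_{uv}\lambda_v\lambda_u^*+R_{uv}\big).$$
For unit vectors $f,f'\in\mathcal H_m$, Cauchy–Schwarz and (9) give
$$|\langle E_{ab}f,f'\rangle|\le\frac{\|W\|\rho(V)}k+\frac1{kN}\sum_{u\in V_a}\|\nabla_uf\|\sum_{v\in V_b}\|\nabla_vf'\|\le\frac{\|W\|\rho(V)}k+\frac mN.$$
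As $E_{ab}$ preserves $\mathcal H_m$, this and (11) prove the first assertion.

As $L_a^*$ preserves $\mathcal H_m$, we have $\|L_a^*\|_m\le\|L_a\|_m$. The last bound then follows from
$$\|L_af\|^2=\|f\|^2+q\|L_a^*f\|^2+\langle E_{aa}f,f\rangle.\qquad∎$$

**Lemma 7.** *The Erdős–Rényi graph satisfies $\eta(\Gamma)\le2k^{-1/10}$ with probability tending to one.*

*Proof.* For $j=\lceil k^{1/10}\rceil$, a union bound gives $\mathbb P(\omega(V)\ge j)\le(rk)^j|q|^{\binom j2}\to0$.

The symmetric matrix $W+qI$ has zero diagonal. Its entries above the diagonal are independent, centred and bounded by $1$. In $\mathbb E\operatorname{Tr}(W+qI)^4$, a closed walk $v_1v_2v_3v_4$ can therefore contribute only if $v_1=v_3$ or $v_2=v_4$. So this expectation is at most $2(rk)^3$. By Markov's inequality, $\|W\|\le k^{4/5}+1\le 2k^{4/5}$ with probability tending to one. Multiplying the two bounds proves the lemma. ∎

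## 4. Proof of Theorem 1

**Reductions.** The vector $s_w\Omega$ equals $e_w$ plus terms of lower degree. So the vectors $s_w\Omega$ with $|w|\le d$ form a basis of $\Pi_dF$. If $(\xi_w)$ is the dual basis, the coefficients of $P$ are
$$A_w=(\mathrm{id}\otimes\langle\,\cdot\,\Omega,\xi_w\rangle)(P(s)).$$
Hence there is a constant $C_d$, independent of $D$, such that
$$C_d^{-1}\Lambda(P)\le\|P(s)\|\le C_d\Lambda(P).\tag{12}$$
In particular, conclusion 1 follows from conclusion 2.

Condition on the graph. For each $k$, choose a nearly worst polynomial, and a worst graph among those satisfying the bound of Lemma 7. This reduces the theorem to the following statement.

> Let $\Gamma_k$ be deterministic graphs with $\eta(\Gamma_k)\to0$. Let $P_k$ be polynomials of degree at most $d$ with $\|P_k(s)\|=1$ and coefficient size at most $D_k$. Then conclusion 3 holds, and $\|P_k(X^{(k)})\|\to1$ in probability.

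By decreasing $D_k$, we may assume that $P_k$ has coefficients in $M_{D_k}$. By (12), these coefficients are bounded uniformly in $k$.

**The limit algebra.** For each $k$, take the space $\mathcal H$ and the operators $L_a$ of Section 3, with $D=D_k$. Let $\mathcal B=\prod_kM_{D_k}$ be the $C^*$-algebra of bounded sequences, acting on the factors $\mathbb C^{D_k}$. It commutes with the sequences $L_a$.

On the $*$-algebra of operator sequences $Z=(Z_k)$ generated by $\mathcal B$ and the $L_a$, define
$$\|Z\|_{\lim}=\sup_{m_k=o(N_k)}\ \limsup_{k\to\infty}\|Z_k\|_{m_k}.$$
The supremum is over sequences of nonnegative integers. Each such $Z$ raises degrees by at most some $j$ independent of $k$, and
$$\|Z'_kZ_k\|_m\le\|Z'_k\|_{m+j}\|Z_k\|_m,\qquad\|Z_k\|_m^2\le\|Z_k^*Z_k\|_m.$$
By Lemma 6, $\|\cdot\|_{\lim}$ is finite on the generators and their adjoints. Since $m_k+j=o(N_k)$, the first inequality shows that it is finite everywhere and submultiplicative. The second gives $\|Z\|_{\lim}^2\le\|Z^*Z\|_{\lim}$. So it is a $C^*$-seminorm.

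Lemma 6 also gives $\|E_{ab}\|_{\lim}=0$. In the associated $C^*$-algebra, the $L_a$ therefore satisfy (1) exactly. We represent this algebra faithfully on a Hilbert space, so that Theorem 2 applies.

**The upper bound.** The sequence $(P_k)$ is a single polynomial with coefficients in $\mathcal B$. Let $Z_k=P_k(L+L^*)$, which is multiplication by $P_k(X^{(k)})$. By (3),
$$\|Z\|_{\lim}\le\sup_k\|P_k(s)\|=1.$$

Choose integers $p=p_k\to\infty$ with $\log(n_kD_k)=o(p_k)$ and $p_k=o(N_k)$. Then $\|Z_k^*Z_k\|_{2dp}\le1+\varepsilon$ for large $k$. Let $e$ run over an orthonormal basis of $\mathbb C^{D_k}\otimes\mathbb C^{n_k}$, viewed as constant polynomials. For $j\le p$, the polynomial $(Z_k^*Z_k)^je$ has degree at most $2dp$. Hence
$$\mathbb E\|P_k(X^{(k)})\|^{2p}\le\mathbb E\operatorname{Tr}|P_k(X^{(k)})|^{2p}=\sum_e\langle(Z_k^*Z_k)^pe,e\rangle\le n_kD_k(1+\varepsilon)^p.$$
By Markov's inequality,
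$$\mathbb P\big(\|P_k(X^{(k)})\|>1+\varepsilon\big)\le n_kD_k(1+\varepsilon)^{-p_k}\to0.$$

**Convergence of traces.** Let $Q$ be a scalar polynomial. Use (1) to rewrite $Q(t+t^*)$ as a sum $\sum b_{uv}t_ut_v^*$ over words $u,v$. Since $\ell_a^*\Omega=0$, we have $\tau(Q(s))=b_{\varnothing\varnothing}$. Since (1) holds in the limit algebra,
$$\Big\|Q(L+L^*)-\sum b_{uv}L_uL_v^*\Big\|_0\to0.$$
Each $L_a^*$ kills constants, so
$$\mathbb E\operatorname{tr}Q(X^{(k)})=\frac1{n_kD_k}\sum_e\langle Q(L+L^*)e,e\rangle\to b_{\varnothing\varnothing}=\tau(Q(s)).\tag{13}$$

By the product rule and cyclicity of the trace, there are polynomials $Q_a$, independent of $k$, such that for every vertex $v\in V_a$,
$$\partial_{v\alpha}\operatorname{tr}Q(X^{(k)})=k^{-1/2}\operatorname{tr}\big(B_{v\alpha}Q_a(X^{(k)})\big).$$
Apply the Gaussian Poincaré inequality $\operatorname{Var}f\le\sum_i\mathbb E|\partial_if|^2$. Then, for each $v$, apply Bessel's inequality using (8). This gives
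$$\operatorname{Var}\operatorname{tr}Q(X^{(k)})\le N_k^{-2}\sum_a\mathbb E\operatorname{tr}(Q_a^*Q_a)(X^{(k)}).$$
The right side tends to zero by (13). This proves conclusion 3.

**The lower bound.** Fix $j\ge1$, and put $\Pi=\Pi_{2jd}$ and $Q_k=(P_k^*P_k)^j$. Apply (2) with $\mathcal B=M_{D_k}$ and $T=1\otimes\ell$. We obtain
$$1=\|Q_k(s)\|\le C(2jd+1)^2\,\|\Pi Q_k(s)\Pi\|.\tag{14}$$

Define a random linear map $\Psi_k:\Pi F\to L^2(M_{n_k},\operatorname{tr})$ by $\Psi_k(s_w\Omega)=X_w^{(k)}$ for $|w|\le2jd$. Let matrices act on $L^2(M_{n_k},\operatorname{tr})$ by left multiplication. The space $\Pi F$ is finite-dimensional, so conclusion 3 implies that, for every word $w$,
$$\Psi_k^*X_w^{(k)}\Psi_k\to\Pi s_w\Pi\quad\text{in norm, in probability.}$$
The empty word gives $\|\Psi_k\|\to1$ in probability. Since $Q_k$ has bounded degree and bounded coefficients,
$$\|\Pi Q_k(s)\Pi\|\le\|\Psi_k\|^2\,\|P_k(X^{(k)})\|^{2j}+o_{\mathbb P}(1).$$
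Combining this with (14), with probability tending to one,
$$\|P_k(X^{(k)})\|\ge\big(2C(2jd+1)^2\big)^{-1/(2j)}.$$
The right side exceeds $1-\varepsilon$ if $j$ is chosen large enough. This proves conclusion 2 and completes the proof of Theorem 1. ∎
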